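\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{Diam}
\DeclareMathOperator{\area}{Area}

\begin{document}

\title{Spaces of Nagata Dimension 1 Need Not Embed into $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact, geodesic, doubling metric space of Nagata dimension 1 that admits no Lipschitz light map into $L_1$. Thus it has no bi-Lipschitz embedding into $L_1$, and its Lipschitz dimension is infinite, which answers a question of David. It contains $N$-point subsets whose $L_1$ distortion is of order $\sqrt{\log N}$, the largest order possible in any doubling space.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CK13}, Cheeger and Kleiner showed that a metric space admitting a Lipschitz light map into the line, that is, a space of Lipschitz dimension at most 1, has a bi-Lipschitz embedding into $L_1$. Such a space is also at most one-dimensional in the sense of Nagata, a condition that can be checked one scale at a time. David asks in \cite[Question 6.4]{David21} whether some compact space of Nagata dimension 1 has Lipschitz dimension greater than 1. Many natural candidates have been ruled out. The Lipschitz dimension equals 1 for metric trees and the standard Sierpi\'nski carpets \cite{David21}, for bounded turning Jordan circles and arcs by a theorem of Freeman \cite{Freeman22}, for quasiconformal trees \cite{FG23}, and for the standard slit carpet \cite{EJ26}.

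Behind this question lies the embedding problem itself: does every space of Nagata dimension 1 embed into $L_1$? A positive answer would contain both the theorem of Cheeger and Kleiner and the recent embedding theorem for graphs of bounded treewidth \cite{OpenAI26}, since these graphs have Nagata dimension at most 1 with uniform constants \cite{Liu23}. We show that the answer is negative, even for geodesic doubling spaces, and we determine the exact order of the failure (see Section~\ref{S:defs} for definitions).

\begin{theorem}\label{T:main}
For every $\varepsilon>0$, there exists a compact geodesic metric space $X$, of Nagata dimension $1$ and Assouad dimension less than $2+\varepsilon$, with the following properties.
\begin{enumerate}
\item There is no Lipschitz light map from $X$ into $L_1$.
\item There is a constant $C$ such that, for every $N\geq2$, some $N$-point subset of $X$ has $L_1$ distortion at least $C^{-1}\sqrt{\log N}$.
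\end{enumerate}
\end{theorem}

Both the Nagata dimension and the rate are optimal. A space of Nagata dimension 0 has Lipschitz dimension 0 \cite[Proposition 6.3]{David21}, and so it embeds into $L_1$. The $N$-point subsets of a doubling space embed into Hilbert space, and hence into $L_1$, with distortion $O(\sqrt{\log N})$ \cite{GKL03}. By \cite{NS11} and \cite{KLMN05}, the same holds in any space of finite Nagata dimension.

Every Euclidean space embeds isometrically into $L_1$, so Theorem~\ref{T:main} settles David's question.

\begin{corollary}\label{C:David}
There exists a compact, geodesic, doubling metric space of Nagata dimension $1$ and infinite Lipschitz dimension.
\end{corollary}

The result of \cite{Freeman22} shows that quasisymmetric maps preserve the Lipschitz dimension of an interval, and one may ask whether this is true of every space of Lipschitz dimension 1. The next theorem links that problem to ours.

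\begin{theorem}[Theorem 1.5 of \cite{David24}]\label{T:David}
If $(X,d)$ has Nagata dimension $n<\infty$ and $0<s<1$, then $(X,d^s)$ has Lipschitz dimension $n$.
\end{theorem}

The identity map from $(X,d^{1/2})$ to $(X,d)$ is quasisymmetric. If $(X,d)$ is geodesic and doubling, then $(X,d^{1/2})$ is bounded turning and doubling. This gives the following.

\begin{corollary}\label{C:qs}
There exists a compact, doubling, bounded turning space of Lipschitz dimension $1$ with a quasisymmetric image that has infinite Lipschitz dimension and no bi-Lipschitz embedding into $L_1$.
\end{corollary}

The space $X$ is a limit of explicit finite graphs, for which we obtain a discrete form of Theorem~\ref{T:main}.

\begin{theorem}\label{T:graphs}
There exist an absolute constant $C$ and arbitrarily large finite connected unweighted graphs, of maximum degree at most $12$, whose vertex sets $V$ are $C$-doubling, have Nagata dimension at most $1$ with constant $C$, and have $L_1$ distortion at least $C^{-1}\sqrt{\log|V|}$.
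\end{theorem}

We next recall the earlier doubling spaces that do not embed into $L_1$. The first was the three-dimensional Heisenberg group \cite{CK10a}. The closest to ours is the diamondfold of Lee and Sidiropoulos \cite{LS11}, which is built by repeatedly gluing copies of squares along their boundaries. It is two-dimensional, and it gives the lower bound $\sqrt{\log N/\log\log N}$. Naor and Young \cite{NY18} obtained the sharp bound $\sqrt{\log N}$ in the five-dimensional Heisenberg group. Our lower bound follows a scheme developed in \cite{CK10b,LR10,CKN11} and used over the plane in \cite{LS11}: a map into $L_1$ is decomposed into cuts, and at most scales these cuts are nearly monotone along lines. An elementary estimate for subsets of the boundary of a square (Lemma~\ref{L:plane}) allows us to carry out this scheme with no loss.

The main difficulty is to reduce the dimension to 1 while retaining lines in all directions. Removing parts of a square would interrupt the lines. Instead, we replace the middle of the square by a nine-fold cover, branched in nine small squares. Each small square is nine times shorter than the original, and its boundary is covered nine times. The new boundary circles therefore have exactly the length of the old one. As a result, a retraction onto the old boundary can be chosen to be isometric on each new circle, and the construction can be iterated with no growth in the Lipschitz constant. Covering spaces also appear in an iterative construction of Schioppa \cite{Schioppa16}, and our replacement rule is reminiscent of the Pontryagin surfaces in \cite{BL08}. The collar that we use to keep the space doubling is modeled on the Laakso graphs of \cite{LP01}.

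Section~\ref{S:defs} fixes terminology, and Section~\ref{S:prelims} describes the building block and the complexes made from it. In Section~\ref{S:space} we construct $X$ and estimate its dimensions. Section~\ref{S:ineq} contains the key inequality for maps into $L_1$, from which we deduce Theorems~\ref{T:main} and~\ref{T:graphs} in Section~\ref{S:proof}. The proofs of these two theorems do not rely on any of the results cited above.

\section{Basic Definitions}\label{S:defs}

Set $\mathsf{N}:=\{0,1,2,\dots\}$, and let $\mathsf{R}$ be the real line. The notation $a\lesssim b$ means that $a\leq Cb$ for an absolute constant $C$. The symbol $L_1$ stands for the real space $L_1(Z)$ of an arbitrary measure space $Z$, with norm $\|\cdot\|$. The \textit{$L_1$ distortion} of a metric space $(Y,d)$ is the infimum of those $D\geq1$ for which some $f:Y\to L_1$ satisfies
\[D^{-1}d(x,y)\leq\|f(x)-f(y)\|\leq d(x,y)\quad\text{for all }x,y\in Y.\]

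Two points of a metric space lie in the same \textit{$r$-component} if they are joined by a finite sequence in that space whose steps have size at most $r$. A map $F:Y\to Y'$ is \textit{Lipschitz light} if, for some $C$, it is $C$-Lipschitz and the $r$-components of $F^{-1}(W)$ have diameter at most $Cr$ whenever $r>0$ and $\diam(W)\leq r$. A connected set has only one $r$-component, so such a map satisfies
\begin{equation}\label{E:light}
\diam(K)\leq C\diam(F(K))\quad\text{for every connected }K\subset Y.
\end{equation}
The \textit{Lipschitz dimension} of $Y$ is the least $n$ for which there is a Lipschitz light map $Y\to\mathsf{R}^n$, and it is infinite if there is no such $n$.

A space has \textit{Nagata dimension at most $n$ with constant $C$} if, for every $s>0$, it has a cover by sets of diameter at most $Cs$ such that each set of diameter at most $s$ meets at most $n+1$ members of the cover. Its \textit{Nagata dimension} is the least $n$ for which this holds with some constant; see \cite{LS05}. Its \textit{Assouad dimension} is the infimum of those $a$ for which, for some $C$ and all $0<r\leq R$, each ball of radius $R$ can be covered by at most $C(R/r)^a$ balls of radius $r$. A space is \textit{$C$-doubling} if each ball can be covered by $C$ balls of half the radius. Spaces of finite Assouad dimension are doubling.

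The next two notions are needed only for Corollary~\ref{C:qs}. A space is \textit{bounded turning} if any two points lie in a continuum of diameter at most a fixed multiple of their distance. A homeomorphism $F$ is \textit{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$, the inequality $d(x,y)\leq t\,d(x,z)$ always implies $d(F(x),F(y))\leq\eta(t)\,d(F(x),F(z))$.

We regard graphs as one-dimensional complexes, so that they contain the interior points of their edges. Finally, let $Q:=[0,1]^2$. A \textit{$k$-square} is one of the $81^k$ closed squares of side length $9^{-k}$ in the standard subdivision of $Q$. For any square $S$, we write $\frac13S$ for the concentric square with one third of its side length.

\section{Preliminary Results}\label{S:prelims}

Denote the $1$-squares by $Q_{ij}:=[\frac{i-1}9,\frac i9]\times[\frac{j-1}9,\frac j9]$, where $1\leq i,j\leq9$. The \textit{collar} $A$ is the union of the $32$ squares that meet $\partial Q$. The \textit{holes} are the nine squares $Q_{ij}$ with $i,j\in\{3,5,7\}$. Let $P$ be the union of the remaining $40$ squares. Thus $A$ is an annulus, and $P$ is a connected surface bounded by ten disjoint circles: the boundaries of the holes and the \textit{seam} $A\cap P$.

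Assign to each loop in $P$ the sum of its winding numbers about the centers of the holes. This homomorphism defines a connected infinite cyclic cover $\tilde P\to P$. Let $\tau$ be the generator of the deck group such that a loop with sum $j$ lifts to paths from $x$ to $\tau^jx$. The preimage of the boundary of each hole is a single line, which $\tau$ translates by $4/9$. The seam, oriented counterclockwise, has sum $9$. Its preimage therefore consists of nine lines $\Lambda,\tau\Lambda,\dots,\tau^8\Lambda$, and $\tau^9$ translates each of them by one counterclockwise circuit.

Let $\tilde A\to A$ be the universal cover, and let $\sigma$ be the deck transformation given by one counterclockwise circuit. Write $\Lambda'\subset\tilde A$ for the line over the seam. Choose a homeomorphism $\varphi:\Lambda'\to\Lambda$ that commutes with the projections. Then $\varphi\sigma=\tau^9\varphi$. We form a connected square complex $B$ from $\tilde A\sqcup\tilde P$ by identifying
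\[z\sim\tau^j\varphi(z)\qquad(z\in\Lambda',\ 0\leq j\leq8).\]
Its squares are Euclidean squares of side length $1/9$, and the projection $B\to Q$ is isometric on each of them. The maps $\sigma$ and $\tau^9$ combine to give an automorphism $T$ of $B$ that commutes with the projection. The group generated by $T$ acts freely, with $32+9\cdot40=392$ orbits of squares.

The complex $B$ has one \textit{outer line}, lying over $\partial Q$, and nine \textit{inner lines}, lying over the boundaries of the holes. These lines are pairwise disjoint, and \textit{$T$ translates all ten of them by the same length $4$}. For an integer $\nu\geq1$, define the \textit{block} $B_\nu:=B/\langle T^\nu\rangle$. Its outer circle covers $\partial Q$ with degree $\nu$, and each of its nine inner circles covers the boundary of a hole with degree $9\nu$. We give these ten circles their length metrics. Each has length $4\nu$.

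\begin{lemma}\label{L:block}
There is an absolute constant $L\geq1$ such that every $B_\nu$ has a retraction $\rho$ onto its outer circle with the following properties.
\begin{enumerate}
\item The map $\rho$ is $L$-Lipschitz on each square.
\item The map $\rho$ takes each inner circle isometrically onto the outer circle.
\item Each point $x$ of the $1$-skeleton of $B_\nu$ is joined to $\rho(x)$ by a path in the $1$-skeleton of length at most $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first define a continuous function $h:B\to\mathsf{R}$ such that $h\circ T=h+4$. On each of the ten lines, let $h$ be an arc-length coordinate that increases in the direction of $T$. Set $h=0$ at one vertex from each remaining orbit of vertices, and extend to the orbit by the rule $h\circ T=h+4$. Then extend $h$ affinely over edges and bilinearly over squares.

Let $\tilde\rho(x)$ be the point of the outer line at which $h$ takes the value $h(x)$. This is a retraction that commutes with $T$ and is isometric on each inner line. It is uniformly Lipschitz on squares, because there are finitely many orbits of squares. To bound the distance from $x$ to $\tilde\rho(x)$ in the connected $1$-skeleton, we may apply a power of $T$ and assume that $x$ lies in a fixed finite subgraph. Then $\tilde\rho(x)$ lies in a fixed compact arc, so this distance is bounded. The map induced by $\tilde\rho$ on $B_\nu$ has the required properties.
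\end{proof}

For the rest of the paper we fix an integer $q\geq1$. Its only purpose is to bring the Assouad dimension close to $2$, and the reader may wish to take $q=1$.

A \textit{cell of degree $\nu$} over a square $S$ is the cone $c$ on a connected $\nu$-fold cover $\partial c\to\partial S$. The covering map extends radially to a projection $\pi:c\to S$, which sends the apex to the center of $S$ and is a $\nu$-fold cover elsewhere. We write $S(c):=S$ and $\deg(c):=\nu$. The circle $\partial c$ consists of $4\nu$ edges, each lying over a side of $S$. A cell of degree $1$ is a copy of $S$, and we call it \textit{flat}.

We now define finite complexes $X_k$, with projections $\pi:X_k\to Q$. The cells of $X_k$ lie over $k$-squares, and are said to be of \textit{generation $k$}. Let $X_0:=Q$ be a single flat cell. To obtain $X_{k+1}$, treat each cell $c$ of $X_k$ as follows.
\begin{itemize}
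\item If $c$ is flat and $k\notin q\mathsf{N}$, then $c$ is \textit{subdivided} into $81$ flat cells.
\item Otherwise, $c$ is \textit{replaced}. Set $\nu:=\deg(c)$, remove the interior of $c$, and take a copy of $B_\nu$, scaled so as to lie over $S(c)$. Identify its outer circle with $\partial c$ by a homeomorphism that commutes with the projections. Regard its squares as flat cells, and attach a cell of degree $9\nu$ along each inner circle.
\end{itemize}
In both cases the new cells are the \textit{children} of $c$. Note that every non-flat cell is replaced, as is every cell whose generation belongs to $q\mathsf{N}$.

Let $G_k$ be the union of the boundaries of the cells of $X_k$. It is a connected graph with edges of length $9^{-k}$. We write $V_k$ for its vertex set and $d_k$ for its length metric. We emphasize that $d_k$ is defined using only paths in $G_k$. The graph $G_{k+1}$ contains $G_k$, with each edge divided into nine. The projections agree on $G_k$, where they preserve the lengths of paths.

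Given a cell $c$ of generation $k\leq n$, let $X_n(c)$ be the union of its descendants of generation $n$, and let $G_n(c):=X_n(c)\cap G_n$. By construction, the sets $X_n(c)$ belonging to the cells of generation $k$ cover $X_n$ and meet one another only in $G_k$. Moreover,
\begin{equation}\label{E:boundary}
X_n(c)\cap G_k=\partial c=X_n(c)\cap\pi^{-1}(\partial S(c)).
\end{equation}

We also give each cell a \textit{weight}, starting from $w(Q):=1$. If $c$ is replaced, then its children outside the collar have weight $w(c)/9$. All other children of a cell $c$ have weight $w(c)$.

\begin{lemma}\label{L:weights}
The following statements hold for every $n\in\mathsf{N}$.
\begin{enumerate}
\item If $c$ is a cell of generation at most $n$ and $S\subset S(c)$ is an $n$-square, then the sum of $w(c')\deg(c')$ over the cells $c'$ of $X_n(c)$ lying over $S$ equals $w(c)\deg(c)$.
\item If an edge $e$ of $G_n$ lies over the common side of two $n$-squares $S$ and $S'$, then the cells over $S$ that contain $e$ have the same total weight as the cells over $S'$ that contain $e$.
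\item Each edge of $G_n$ lies in at most $10$ cells of $X_n$, and each vertex of $G_n$ has degree at most $12$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), it suffices to consider a single replacement of a cell of degree $\nu$ and weight $w$. Over a square of the collar there are $\nu$ flat children of weight $w$. Over a square of $P$ there are $9\nu$ flat children of weight $w/9$. Over a hole there is one child, of degree $9\nu$ and weight $w/9$.

We prove (2) and (3) by induction. If $e$ is part of an edge of $G_{n-1}$, then each cell containing that edge has exactly one child containing $e$. This child has the same weight as its parent and lies on the same side of $e$. If $e$ lies on a new seam, then it has one cell of some weight $w$ on one side and nine cells of weight $w/9$ on the other. Every other new edge has one cell on each side, and these have equal weights.

No new edges are attached at the vertices of $G_{n-1}$, apart from the subdivision of the old ones. A new vertex in an old edge has degree at most $2+10$. A vertex on a new seam has degree at most $2+1+9$, and all other new vertices have degree at most $4$.
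\end{proof}

Define the \textit{mass} of a cell of generation $k$ by $m(c):=81^{-k}w(c)\deg(c)$. By Lemma~\ref{L:weights}(1), each generation has total mass $1$. The non-flat children of $c$ have total mass at most $m(c)/9$. Hence, if $\mathcal{F}_k$ denotes the set of flat cells of generation $k$, then
\begin{equation}\label{E:mass}
\sum_{c\in\mathcal{F}_k}m(c)\geq\frac89.
\end{equation}

\section{Constructing a space $X$ of Nagata dimension 1}\label{S:space}

We begin by showing that the graphs $G_n$ stay close to $G_k$, and that they retract onto it with a uniform Lipschitz constant when $k\in q\mathsf{N}$.

\begin{lemma}\label{L:dense}
Let $c$ be a cell of generation $k\leq n$. Each point of $G_n(c)$ is joined to $\partial c$ by a path in $G_n(c)$ of length at most $2L9^{-k}$. If $c$ is flat, then $G_n(c)$ has $d_n$-diameter at most $6L9^{-k}$.
\end{lemma}

\begin{proof}
If $c'$ has generation $j$, then each point of $G_{j+1}(c')$ is joined to $\partial c'$ by a path in $G_{j+1}(c')$ of length at most $L9^{-j}$. This is clear if $c'$ is subdivided, and it follows from Lemma~\ref{L:block}(3) otherwise. Summing over $k\leq j<n$ proves the first claim. The second follows because the boundary of a flat cell of generation $k$ has length $4\cdot9^{-k}$.
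\end{proof}

\begin{lemma}\label{L:retract}
Let $c$ be a cell of generation $k$ that is replaced. For every $n\geq k$ there is a retraction $r_c:G_n(c)\to\partial c$ that increases the lengths of paths by a factor of at most $L$ and satisfies
\[d_n(x,r_c(x))\leq2L^29^{-k}\quad\text{for all }x\in G_n(c).\]
The retraction defined on $G_{n+1}(c)$ extends the one defined on $G_n(c)$.
\end{lemma}

\begin{proof}
We use induction on $n-k$, starting with the identity map. Suppose that $n>k$, and let $\rho$ be the retraction from Lemma~\ref{L:block} for the scaled block that replaces $c$. We define $r_c$ separately on $G_n(c')$ for each child $c'$ of $c$.

If $c'$ is flat, identify $S(c')$ with the square $c'$ of the block, and set $r_c:=\rho\circ\pi$ on $G_n(c')$. If $c'$ is not flat, then it is itself replaced, and we set $r_c:=\rho\circ r_{c'}$ on $G_n(c')$. Both formulas agree with $\rho$ on $\partial c'$. They therefore define a retraction of $G_n(c)$ onto $\partial c$, and the definitions for different $n$ are compatible.

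In the first case $\pi$ preserves lengths and $\rho$ is $L$-Lipschitz on $c'$. In the second case $r_{c'}$ increases lengths by a factor of at most $L$, and $\rho$ is isometric on $\partial c'$. Thus $r_c$ is $L$-Lipschitz on every edge, which gives the assertion about paths.

Finally, let $x\in G_n(c')$. If $c'$ is flat, use Lemma~\ref{L:dense} to join $x$ to a point $y\in\partial c'$. Passing from $x$ to $y$, then to $\rho(y)=r_c(y)$, and then to $r_c(x)$, we obtain
\[d_n(x,r_c(x))\leq2L9^{-k-1}+L9^{-k}+2L^29^{-k-1}\leq2L^29^{-k}.\]
If $c'$ is not flat, passing through $r_{c'}(x)$ gives
\[d_n(x,r_c(x))\leq2L^29^{-k-1}+L9^{-k}\leq2L^29^{-k}.\qedhere\]
\end{proof}

Let $k\in q\mathsf{N}$. Every cell of generation $k$ is replaced, so the maps $r_c$ combine to give a retraction $R_k:\bigcup_nG_n\to G_k$. It is $L$-Lipschitz from $(G_n,d_n)$ to $(G_k,d_k)$ for each $n\geq k$. The distances $d_n(x,y)$ are non-increasing in $n$, and we define $d:=\lim_nd_n$ on $\bigcup_nG_n$. Since $R_k$ fixes $G_k$, we have
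\begin{equation}\label{E:bilip}
d\leq d_k\leq L\,d\quad\text{on }G_k,\text{ for }k\in q\mathsf{N}.
\end{equation}
In particular, $d$ is a metric. We define $(X,d)$ to be the completion of $\bigcup_nG_n$. For $k\in q\mathsf{N}$, the map $R_k$ extends to $X$, where it satisfies
\begin{equation}\label{E:retract}
d_k(R_k(x),R_k(y))\leq L\,d(x,y)\quad\text{and}\quad d(x,R_k(x))\leq2L^29^{-k}.
\end{equation}

\begin{lemma}\label{L:nagata}
The space $X$ is compact and geodesic, and its Nagata dimension is $1$.
\end{lemma}

\begin{proof}
By \eqref{E:retract}, the complete space $X$ is totally bounded, and $\diam(X)\lesssim1$. Any two points of $\bigcup_nG_n$ have approximate midpoints for $d$, namely their $d_n$-midpoints for large $n$. By compactness, any two points of $X$ have a midpoint. Hence $X$ is geodesic. Since it is connected and is not a point, its Nagata dimension is at least $1$.

Let $s>0$. If $2Ls\geq1$, we use the cover consisting of $X$ alone. Otherwise, let $k\in q\mathsf{N}$ be maximal such that $2Ls<9^{-k}$. For $v\in V_k$, set
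\[U_v:=\{x\in X\,|\,d_k(R_k(x),v)\leq9^{-k}/2\}.\]
These sets cover $X$, and \eqref{E:retract} gives
\[\diam(U_v)\leq(1+4L^2)9^{-k}\lesssim9^qs.\]
Suppose that $\diam(W)\leq s$. Fix $x\in W$ and an edge $e$ of $G_k$ containing $R_k(x)$. If $W$ meets $U_v$, then $d_k(R_k(x),v)\leq Ls+9^{-k}/2<9^{-k}$, and so $v$ is an endpoint of $e$. Thus $W$ meets at most two members of the cover.
\end{proof}

\begin{lemma}\label{L:assouad}
The Assouad dimension of $X$ is at most $2+\log(6q)/(q\log9)$. Moreover, $81^n\leq|V_n|\leq4\cdot473^n$ for every $n\in\mathsf{N}$.
\end{lemma}

\begin{proof}
A \textit{flag} of generation $k$ is a pair $(c,e)$, where $c$ is a cell of generation $k$ and $e$ is one of the $4\deg(c)$ edges of $\partial c$. It is \textit{flat} if $c$ is flat. We will give each flag of generation $k+1$ a parent flag of generation $k$, in such a way that the distance between their edges is $\lesssim9^{-k}$.

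If $c$ is subdivided, we distribute the flags of its children evenly among its four flags, each of which receives $81$ flat flags. To treat the cells that are replaced, we work in $B$. The outer line consists of unit segments lying over the sides of $Q$, and these form $4$ orbits under $T$. There are $4\cdot392$ orbits of pairs consisting of a square and one of its edges, and $4\cdot81$ orbits of edges in the inner lines. Since the action is free, we can fix an equivariant assignment in which each unit segment receives $392$ objects of the first kind and $81$ of the second. There are finitely many orbits, so each object lies within a bounded distance of its segment in the $1$-skeleton. The assignment descends to every $B_\nu$. Each flag of a replaced cell thereby receives $392$ flat flags and $81$ non-flat flags.

There are thus at most $4\cdot473^n$ flags of generation $n$, which gives the upper bound for $|V_n|$. The lower bound holds because $\pi(V_n)$ contains all corners of $n$-squares. By induction on $1\leq j\leq q$, a flag of generation $k\in q\mathsf{N}$ has $81^j$ non-flat descendants and $392j\cdot81^{j-1}$ flat descendants in generation $k+j$. It therefore has at most $6q\cdot81^q$ descendants in generation $k+q$.

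Now let $k\in q\mathsf{N}$ and $n=k+iq$, and consider a ball of radius $9^{-k}$ in $X$. By \eqref{E:retract}, each point of the ball is at distance $\lesssim9^{-n}$ from the edge of a flag of generation $n$. The ancestor of this flag in generation $k$ has its edge at distance $\lesssim9^{-k}$ from the center of the ball. By \eqref{E:bilip} and Lemma~\ref{L:weights}(3), the number of such ancestors is $\lesssim1$. Hence the ball is covered by $\lesssim(6q\cdot81^q)^i$ sets of diameter $\lesssim9^{-k-iq}$. The bound on the Assouad dimension follows.
\end{proof}

\section{Estimating Lipschitz maps into $L_1$}\label{S:ineq}

Throughout this section we fix $n\in\mathsf{N}$ and a $1$-Lipschitz map $f:(V_n,d_n)\to L_1$. Our goal is to show that, in most flat cells, $f$ nearly identifies the points that have the same projection to $Q$.

We first extend $f$ by rounding. For $x\in G_n$, let $\hat x\in V_n$ be a nearest vertex, with a fixed choice at the midpoint of each edge. Extend the map $x\mapsto\hat x$ to each cell of $X_n$, minus its apex, by making it constant along the radii of the cone. Set $f(x):=f(\hat x)$. Note that $\hat x$ lies in the boundary of every cell of $X_n$ that contains $x$. The apexes will play no role. We measure the defect in the triangle inequality by
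\[\Delta(a,x,b):=\|f(a)-f(x)\|+\|f(x)-f(b)\|-\|f(a)-f(b)\|\geq0.\]

Call $p\in Q$ \textit{generic} if it lies in the interior of an $n$-square and is not its center. A point $x\in X_n$ over a generic point lies in a unique cell of $X_n$, whose weight we denote by $w(x)$. Let $k\leq n$, let $c\in\mathcal{F}_k$, and let $p\in S(c)$ be generic. By Lemma~\ref{L:weights}(1), the masses $w(x)/w(c)$ define a probability measure $\mu_{c,p}$ on the finite set $X_n(c)\cap\pi^{-1}(p)$.

Because $c$ is flat, $\pi$ identifies $\partial c$ with $\partial S(c)$. Given a unit vector $\theta$, let $a(p,\theta)$ and $b(p,\theta)$ be the points of $\partial c$ at which the rays from $p$ in the directions $\theta$ and $-\theta$ leave $S(c)$. Writing $\mathbb{E}_\theta$ for the average over all directions, we define
\begin{align*}
\alpha(c)&:=9^{3k}\int_{S(c)}\int\mathbb{E}_\theta\,\Delta(a(p,\theta),x,b(p,\theta))\,d\mu_{c,p}(x)\,dp,\\
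\beta(c)&:=9^{3k}\int_{\frac13S(c)}\iint\|f(x)-f(x')\|\,d\mu_{c,p}(x)\,d\mu_{c,p}(x')\,dp.
\end{align*}
The factor $9^{3k}$ makes both quantities scale invariant.

\begin{theorem}\label{T:ineq}
We have
\[\sum_{k=0}^n\sum_{c\in\mathcal{F}_k}m(c)\beta(c)^2\lesssim1.\]
\end{theorem}

This will follow from Lemmas~\ref{L:alpha} and~\ref{L:beta}. We first check that lines in every direction lift to $X_n$ in a way that reproduces the weights.

\begin{lemma}\label{L:lift}
Let $\lambda$ be a line that meets the interior of $Q$ and contains no corner or center of an $n$-square. There is a random continuous map $\gamma:\lambda\cap Q\to X_n$ such that $\pi\circ\gamma$ is the identity and, for every generic $p\in\lambda\cap Q$ and every $x\in\pi^{-1}(p)$, the probability that $\gamma(p)=x$ is $w(x)$.
\end{lemma}

\begin{proof}
The $n$-squares cut $\lambda\cap Q$ into consecutive closed segments $I_1,I_2,\dots$. A cell of degree $\nu$ over the square containing $I_i$ contains exactly $\nu$ lifts of $I_i$, and we give each of them the weight of the cell. By Lemma~\ref{L:weights}(1), the lifts of $I_1$ have total weight $1$.

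A point $y\in X_n$ over the common endpoint of $I_i$ and $I_{i+1}$ lies in the interior of an edge of $G_n$. Each cell containing this edge contains exactly one lift of $I_i$ or $I_{i+1}$ with endpoint $y$. By Lemma~\ref{L:weights}(2), the lifts of $I_i$ that end at $y$ have the same total weight as the lifts of $I_{i+1}$ that begin at $y$.

Choose a lift of $I_1$ with probability equal to its weight. At each subsequent step, choose among the lifts that continue the path, with probabilities proportional to their weights. By induction, every lift of every $I_i$ is used with probability equal to its weight.
\end{proof}

\begin{lemma}\label{L:alpha}
We have $\sum_{k=0}^n\sum_{c\in\mathcal{F}_k}m(c)\alpha(c)\lesssim1$.
\end{lemma}

\begin{proof}
Fix a line $\lambda$ as in Lemma~\ref{L:lift} and one of its lifts $\gamma$. For $k\leq n$, let $\mathcal{P}_k$ be the partition of $\lambda\cap Q$ into segments by the $k$-squares. For a segment $I=[u,u']$, write $\delta(I):=\|f(\gamma(u))-f(\gamma(u'))\|$. For $p$ in the interior of $[u,u']\in\mathcal{P}_k$, write $\Delta_k(p):=\Delta(\gamma(u),\gamma(p),\gamma(u'))$. Define
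\[v_k:=\sum_{I\in\mathcal{P}_k}\delta(I)\quad\text{and}\quad y_k(\gamma):=9^k\int_{\lambda\cap Q}\Delta_k,\]
where the integral is with respect to length.

A segment $I\in\mathcal{P}_n$ misses the center of its square, so its radial projection is an arc shorter than half of the perimeter. The radial projection of $\gamma(I)$ is an arc in $G_n$ of the same length. Allowing for rounding, we get $\diam(f(\gamma(I)))\leq3\cdot9^{-n}$. Since $\mathcal{P}_n$ has at most $2\cdot9^n$ members, it follows that $v_n\leq6$ and $y_n(\gamma)\leq6\sqrt2$.

For $k<n$ and $I\in\mathcal{P}_k$, set
\[\epsilon(I):=\sum_{I'\in\mathcal{P}_{k+1},\,I'\subset I}\delta(I')-\delta(I)\geq0.\]
The triangle inequality gives $\Delta_k\leq\epsilon(I)+\Delta_{k+1}$ almost everywhere on $I$. The length of $I$ is at most $\sqrt2\cdot9^{-k}$, and so
\[y_k(\gamma)\leq\sqrt2\,(v_{k+1}-v_k)+\tfrac19y_{k+1}(\gamma).\]
Summing over $k<n$ and rearranging, we obtain
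\begin{equation}\label{E:line}
\sum_{k=0}^ny_k(\gamma)\leq\tfrac98\bigl(\sqrt2\,v_n+y_n(\gamma)\bigr)\lesssim1.
\end{equation}

Let $\theta$ be the direction of $\lambda$. Suppose that $p\in I\in\mathcal{P}_k$ is generic and that $\gamma(p)\in X_n(c)$ for some $c\in\mathcal{F}_k$. The image under $\gamma$ of the interior of $I$ is connected and avoids $G_k$, so $\gamma(I)\subset X_n(c)$. By \eqref{E:boundary}, its endpoints lie in $\partial c$, and hence they are $a(p,\theta)$ and $b(p,\theta)$. Therefore
\[\Delta_k(p)=\Delta(a(p,\theta),\gamma(p),b(p,\theta)).\]
For each $\theta$, Lemma~\ref{L:lift} applies to almost every line in the direction $\theta$ that meets $Q$. Recall that $m(c)=81^{-k}w(c)$ for $c\in\mathcal{F}_k$. Using Fubini's theorem, and discarding the non-negative contribution of the non-flat cells, we find that
\[\sum_{c\in\mathcal{F}_k}m(c)\alpha(c)\leq\mathbb{E}_\theta\int\mathbb{E}_\gamma\,y_k(\gamma)\,d\lambda.\]
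Here the lines in the direction $\theta$ that meet $Q$ are parametrized by their orthogonal displacement, which ranges over an interval of length at most $\sqrt2$. Now sum over $k$ and apply \eqref{E:line}.
\end{proof}

We turn to the comparison of $\beta$ with $\alpha$. The idea is that, if the two ends of a chord lie on the same side of a cut, then a point over the chord must also lie on that side or else create a defect. The next lemma shows that most points lie on many such chords. For $E\subset\partial Q$ and $p\in\frac13Q$, let $\omega_E(p)$ be the proportion of directions $\theta$ for which the points $a(p,\theta),b(p,\theta)\in\partial Q$ are either both in $E$ or both outside $E$.

\begin{lemma}\label{L:plane}
Suppose that $E\subset\partial Q$ has a finite number $N(E)$ of boundary points relative to $\partial Q$. Then, for $0<t\leq1$,
\[\area\{p\in\tfrac13Q\,|\,\omega_E(p)<t\}\leq40\,t\,N(E).\]
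\end{lemma}

\begin{proof}
If $N(E)=0$, then $\omega_E\equiv1$ and the set is empty. Put $s:=40t$. We may assume that $N(E)\geq1$ and $sN(E)<1$. In particular, $t<1/40$.

Fix $p\in\frac13Q$. With respect to length on $\partial Q$, the random point $a(p,\theta)$ has density $h/(2\pi|p-a|^2)$ at $a$, where $h$ is the distance from $p$ to the side containing $a$. Since $1/3\leq h\leq|p-a|\leq1$, this density lies between $1/20$ and $1/2$. The same is true of $b(p,\theta)$.

Case 1: some arc $J\subset\partial Q$ of length $s$ has exactly half of its length in $E$. Consider the opposite arc $J_p:=\{b(p,\theta)\,|\,a(p,\theta)\in J\}$. If it contains no boundary point of $E$, then it lies entirely in $E$ or entirely outside $E$. In either event, $\omega_E(p)\geq\frac1{20}\cdot\frac s2=t$. Thus, if $\omega_E(p)<t$, then $p$ lies on a segment from a boundary point of $E$ to a point of $J$. For each boundary point, these segments fill finitely many triangles whose heights are at most $1$ and whose bases have total length $s$. The area in question is therefore at most $sN(E)$.

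Case 2: there is no such arc. By continuity, and after replacing $E$ by its complement if necessary, every arc of length $s$ has less than half of its length in $E$. The boundary points of $E$ divide $\partial Q$ into $N(E)$ open arcs, and those contained in $E$ must have length less than $s/2$. Hence $E$ has length less than $1/2$. For every $p\in\frac13Q$, the probability that $a(p,\theta)$ or $b(p,\theta)$ belongs to $E$ is then less than $1/2$. Thus $\omega_E(p)>1/2>t$, and the set in question is empty.
\end{proof}

\begin{lemma}\label{L:beta}
For every $k\leq n$ and $c\in\mathcal{F}_k$, we have $\beta(c)^2\leq640L\,\alpha(c)$.
\end{lemma}

\begin{proof}
Rescale all lengths, as well as $f$, by $9^k$, and identify $S(c)$ with $Q$ and $\partial c$ with $\partial Q$. By a \textit{cut} we mean a set of the form $E=\{x\,|\,\hat x\in U\}$, where $U$ is a non-empty proper subset of $V_n$. Applying the identity
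\[|u-u'|=\int_{\mathsf{R}}|\mathbf{1}_{\{u>s\}}-\mathbf{1}_{\{u'>s\}}|\,ds\]
pointwise to the finitely many functions $f(v)\in L_1$, we obtain numbers $\kappa_E\geq0$ such that
\begin{equation}\label{E:cuts}
\|f(x)-f(x')\|=\sum_E\kappa_E\,|\mathbf{1}_E(x)-\mathbf{1}_E(x')|
\end{equation}
for all $x$ and $x'$, where the sum is over all cuts. Consequently, $\Delta=\sum_E\kappa_E\Delta_E$, where $\Delta_E(a,x,b)$ equals $2$ if $\mathbf{1}_E(a)=\mathbf{1}_E(b)\neq\mathbf{1}_E(x)$ and equals $0$ otherwise.

For a cut $E$, write $N(E)$ and $\omega_E$ for the quantities associated with $E\cap\partial c$. The boundary points of this set are the midpoints of those edges of $G_n$ in $\partial c$ whose endpoints are separated by $E$. Since $f$ is $1$-Lipschitz on $V_n$, summing \eqref{E:cuts} over all edges of $G_n$ in $\partial c$ gives
\begin{equation}\label{E:perimeter}
\sum_E\kappa_EN(E)\leq4.
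\end{equation}

Let $x,x'\in X_n(c)$ lie over a generic point $p\in\frac13Q$, and write $a=a(p,\theta)$ and $b=b(p,\theta)$. If $E$ separates $x$ from $x'$, then $\Delta_E(a,x,b)+\Delta_E(a,x',b)=2$ whenever $\mathbf{1}_E(a)=\mathbf{1}_E(b)$. The average of this sum over $\theta$ is then $2\omega_E(p)$. It follows that, for every cut $E$ and every $0<t\leq1$,
\[|\mathbf{1}_E(x)-\mathbf{1}_E(x')|\leq\mathbf{1}_{\{\omega_E(p)<t\}}+\frac1{2t}\,\mathbb{E}_\theta\bigl(\Delta_E(a,x,b)+\Delta_E(a,x',b)\bigr).\]
Integrate this inequality in $x$, $x'$, and $p$, as in the definition of $\beta(c)$, and sum it with the weights $\kappa_E$. By Lemma~\ref{L:plane} and \eqref{E:perimeter}, we obtain
\[\beta(c)\leq160\,t+\frac{\alpha(c)}t.\]
Lemma~\ref{L:dense} shows that $\beta(c)\leq6L$. If $\beta(c)>0$, we may therefore take $t:=\beta(c)/(320L)$. Then $160\,t\leq\beta(c)/2$, and the lemma follows.
\end{proof}

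Lemmas~\ref{L:alpha} and~\ref{L:beta} together prove Theorem~\ref{T:ineq}.

\section{Proving that $X$ admits no Lipschitz light map into $L_1$}\label{S:proof}

We apply Theorem~\ref{T:ineq} twice. First we use the nine sheets of a block to bound the distortion of $V_n$. Then we use the long boundaries of non-flat cells to rule out Lipschitz light maps.

\begin{lemma}\label{L:distortion}
For $n\geq2$, the $L_1$ distortion of $(V_n,d_n)$ is $\gtrsim\sqrt{n/q}$.
\end{lemma}

\begin{proof}
Suppose that $f:(V_n,d_n)\to L_1$ is $1$-Lipschitz and contracts no distance by a factor greater than $D$. Let $c\in\mathcal{F}_k$, where $k\in q\mathsf{N}$ and $k\leq n-2$. Let $S'\subset\frac13S(c)$ be the $(k+1)$-square in the position of $Q_{44}$. Since $c$ is replaced, it has nine flat children over $S'$, each of weight $w(c)/9$.

Let $p\in\frac13S'$ be generic. Two independent points $x,x'$ with law $\mu_{c,p}$ lie in $X_n(c')$ and $X_n(c'')$, for distinct children $c'$ and $c''$, with probability $8/9$. Since $\frac13S'$ is a union of $n$-squares, $\hat x$ and $\hat x'$ also lie over $\frac13S'$. By \eqref{E:boundary}, any path from $\hat x$ to $\hat x'$ in $G_n$ must then meet $\partial c'$. Its projection joins $\frac13S'$ to $\partial S'$, and so $d_n(\hat x,\hat x')\geq9^{-k}/27$. The area of $\frac13S'$ is $(9^{-k}/27)^2$. Hence
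\[\beta(c)\geq\frac89\cdot\frac1{27^3D}.\]
There are at least $(n-1)/q$ such values of $k$. By \eqref{E:mass} and Theorem~\ref{T:ineq}, we conclude that $(n-1)/(qD^2)\lesssim1$.
\end{proof}

\begin{lemma}\label{L:collapse}
Let $F:X\to L_1$ be $1$-Lipschitz. For every integer $j\geq1$, there is a Jordan circle $K\subset X$ such that $\diam(F(K))\leq17L^29^{-j}\diam(K)$.
\end{lemma}

\begin{proof}
Since $d\leq d_n$, Theorem~\ref{T:ineq} applies to $f:=F|_{V_n}$ for every $n$. By \eqref{E:mass}, if $n$ is large enough in terms of $j$ and $q$, then there exist $k\in q\mathsf{N}$ with $k\leq n-j$ and $c\in\mathcal{F}_k$ such that
\begin{equation}\label{E:small}
\beta(c)\leq9^{-5j}.
\end{equation}
Set $c_0:=c$. For $1\leq i\leq j$, let $c_i$ be the child of $c_{i-1}$ over the central hole. It has degree $9^i$ and weight $9^{-i}w(c)$. Define $K:=\partial c_j$. By the definition of $r_c$ and Lemma~\ref{L:block}(2), the retraction $R_k$ maps $K$ onto $\partial c$. The $d_k$-diameter of $\partial c$ is at least $9^{-k}$, as one sees by projecting to $Q$. Thus \eqref{E:retract} yields
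\begin{equation}\label{E:large}
\diam(K)\geq9^{-k}/L.
\end{equation}

Let $S'$ be a $(k+j)$-square that shares a side with $S(c_j)$. Then $S'\subset\frac13S(c)$. Each edge of $\partial c_j$ over this common side lies in a flat child of $c_{j-1}$ over $S'$, of weight $9^{-j}w(c)$. Since every fourth edge of $\partial c_j$ is of this kind, each point of $K$ is within distance $2\cdot9^{-k-j}$ of the boundary of such a child.

Let $y,y'\in K$, and choose such children $c'$ and $c''$ for $y$ and $y'$, respectively. Suppose that $x\in X_n(c')$ and $x'\in X_n(c'')$ lie over a generic point $p\in S'$. By Lemma~\ref{L:dense}, both $d(y,\hat x)$ and $d(y',\hat x')$ are at most $8L9^{-k-j}$. Therefore
\[\|f(x)-f(x')\|\geq\|F(y)-F(y')\|-16L9^{-k-j}.\]
By Lemma~\ref{L:weights}(1), the set of these pairs $(x,x')$ has measure $9^{-2j}$ with respect to $\mu_{c,p}\times\mu_{c,p}$. The area of $S'$ is $9^{-2k-2j}$, and so
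\[\beta(c)\geq9^{k-4j}\bigl(\|F(y)-F(y')\|-16L9^{-k-j}\bigr).\]
In view of \eqref{E:small}, this gives $\diam(F(K))\leq17L9^{-k-j}$. The lemma now follows from \eqref{E:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Choose $q$ such that $\log(6q)/(q\log9)<\varepsilon$. By Lemmas~\ref{L:nagata} and~\ref{L:assouad}, the space $X$ is compact and geodesic and has the stated dimensions. By Lemma~\ref{L:collapse} and rescaling, no Lipschitz map from $X$ into $L_1$ satisfies \eqref{E:light}. This proves (1).

For (2), we may assume that $N$ is large in terms of $q$, since distortion is always at least $1$. Let $n\in q\mathsf{N}$ be maximal such that $4\cdot473^n\leq N$. By Lemma~\ref{L:assouad}, some $N$-point subset of $X$ contains $V_n$. By \eqref{E:bilip} and Lemma~\ref{L:distortion}, its $L_1$ distortion is $\gtrsim\sqrt{n/q}\gtrsim\sqrt{(\log N)/q}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:graphs}]
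Take $q=1$ and $n\geq2$, and rescale $G_n$ so that its edges have length $1$. By Lemma~\ref{L:weights}(3), its maximum degree is at most $12$. By \eqref{E:bilip}, the space $(V_n,d_n)$ is $L$-bi-Lipschitz equivalent to a subset of the fixed space $X$. Its doubling constant and its constant for Nagata dimension at most $1$ are therefore bounded independently of $n$, and neither is affected by rescaling. Finally, Lemmas~\ref{L:assouad} and~\ref{L:distortion} show that $|V_n|\to\infty$ and that the $L_1$ distortion of $V_n$ is $\gtrsim\sqrt n\gtrsim\sqrt{\log|V_n|}$.
\end{proof}

\end{document}
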